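\documentclass[12pt,a4paper,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mC}{\mathbb C}
\newcommand{\mD}{\mathbb D}
\newcommand{\mF}{\mathbb F}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mR}{\mathbb R}
\newcommand{\mX}{\mathbb X}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\be}{\mathbf e}
\newcommand{\bl}{\lambda}
\newcommand{\bL}{\Lambda}
\newcommand{\D}{\Delta}
\newcommand{\ep}{\varepsilon}

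\begin{document}

\title[Integer zeros of multilinear systems]{Integer zeros of multilinear systems of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bar P$ be a family of multilinear forms with integer coefficients in $m$ blocks of variables. We count its integer zeros whose $i$-th block has size at most $B^{\bl_i}$. With no assumption on the rank or on the singular locus, we show that for $\bl$ outside finitely many hyperplanes this number is $AB^{g\cdot\bl}(1+O(B^{-\delta}))$, where $A,\delta>0$ and $g\in\mZ^m$. In particular the growth exponent in cubes always exists and is an integer. We bound the exponent by the fibre dimensions of subvarieties, and we prove the Hardy--Littlewood formula whenever no proper subvariety has fibres that are too large. For a general system of $c$ forms in $m$ blocks of $n$ variables this gives the formula for $n>mc$. It is false for $n<mc$.
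\end{abstract}

\maketitle

\section{Introduction}

Let $V=V_1\times\dots\times V_m$, where $V_i=\mC^{n_i}$. We call a polynomial on $V$ {\it multilinear with support} $S$, where $\emptyset\ne S\subset\{1,\dots,m\}$, if it is linear in $x_i$ for each $i\in S$ and does not involve the other blocks. Let $\bar P=\{P_j\}_{1\le j\le c}$ be a family of multilinear polynomials with integer coefficients, possibly with different supports, and let $\mX\subset V$ be its zero set. For $t\in\mR^m_{>0}$ put
$$N(t)=\#\{x\in \mX:\ x_i\in\mZ^{n_i},\ \|x_i\|\le e^{t_i}\ \text{ for } 1\le i\le m\},$$
where $\|\cdot\|$ is the maximum norm. We write $|t|=t_1+\dots+t_m$.

Counting the zeros of multilinear systems is what links the rank of a polynomial to its singularities. Kazhdan and Ziegler \cite{KZ} use such counts over finite fields to show that high rank forces a singular locus of high codimension. Rank, codimension and point counts over finite fields have since been compared up to constant factors \cite{KLP,BL,CM,CY}. These questions go back to the work of Davenport, Birch and Schmidt \cite{Da,Bi,Sch}, where the count is over $\mZ$. There a precise answer is known when the singular locus is small. The following is a special case of the main theorem of \cite{Bi}.

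\begin{claim}\label{birch}
Suppose that $m\ge2$, that every $P_j$ has support $\{1,\dots,m\}$, and that the locus where the Jacobian of $\bar P$ has rank $<c$ has codimension $>c(c+1)(m-1)2^{m-1}$ in $V$. Then for some $\delta>0$ the number of integer zeros with $\|x\|\le B$ is $(\fS\fJ+O(B^{-\delta}))B^{\dim V-mc}$, where $\fS$ and $\fJ$ are the singular series and the singular integral (see Section \ref{sec-def}).
\end{claim}

Schindler \cite{Schi} allows two blocks of different sizes. Conditions linear in $c$ were found by Hochfilzer \cite{Ho} for bilinear systems, and for other classes of systems by Rydin Myerson \cite{RM1,RM2} and by Kim and Yeon \cite{KY}. Outside the high rank range there are results for particular systems, such as matrices of given rank \cite{Ka}, pairs of bilinear forms \cite{Ke} and commuting pairs \cite{BSW,LSZ}.

We describe $N(t)$ with no hypothesis on $\bar P$ at all. Put $G=\prod_{i=1}^m\{0,1,\dots,n_i\}$. We begin with the order of growth.

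\begin{theorem}\label{exp}
For every $\bar P$ and every $\bl\in\mR^m_{>0}$ the limit
$$\alpha(\bl)=\lim_{\tau\to\infty}\tau^{-1}\log N(\tau\bl)$$
exists and equals $g\cdot\bl$ for some $g\in G$. In particular, the number of integer zeros with $\|x\|\le B$ is $B^{a+o(1)}$ for an integer $a$.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item Let $P$ be a form of degree $d\ge 2$ over $\mQ$ in $n$ variables, and let $\tilde P$ be its polarization. Schmidt's $g$-invariant of $P$ \cite{Sch}, the analogue over $\mZ$ of the analytic rank, is $(d-1)n-a$ for the system $\tilde P(x_1,\dots,x_{d-1},\cdot)=0$. So this invariant is always an integer.
\item Integrality turns partial bounds into sharp ones. For instance, by \cite{BSW} the number of commuting pairs of $n\times n$ integer matrices of size at most $B$ is $\gg B^{n^2+1}$ and $\ll B^{n^2+2-2/(n+1)}$. Hence it is $B^{n^2+1+o(1)}$. We give this only as an illustration, and refer to \cite{LSZ} for commuting pairs.
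\end{enumerate}
\end{remark}

Our main result is an asymptotic formula. A {\it wall} is a hyperplane $(g-g')\cdot t=0$ with $g\ne g'$ in $G$. A {\it chamber} is a connected component of the complement of the walls in $\mR^m_{>0}$. A {\it compact subcone} of an open cone is the set of positive multiples of the points of a compact subset.

\begin{theorem}\label{main}
For every $\bar P$ and every chamber $\cC$ there exist $g\in G$ and $A>0$ with the following property. For each compact subcone $\cC'\subset\cC$ there is $\delta>0$ such that
$$N(t)=Ae^{g\cdot t}\bigl(1+O(e^{-\delta|t|})\bigr),\qquad t\in\cC'.$$
\end{theorem}

\begin{remark}
Some walls have to be removed. The equation $x_1\cdot x_2=0$ on $\mZ^2\times\mZ^2$ has $\asymp B^2\log B$ solutions with $\|x\|\le B$.
\end{remark}

Next we relate the exponent to rank and to geometry. Let $\pi_i$ be the projection of $V$ that forgets the $i$-th block. For an irreducible closed $Z\subset V$ put
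$$k_i(Z)=\dim Z-\dim\pi_i(Z),\qquad k(Z)=(k_1(Z),\dots,k_m(Z)).$$
Define the {\it weighted rank} $r_\bl(\bar P)$ as the minimum of $\sum_j\sum_{i\in S_j}\bl_i$ over all families $\{Q_j\}$ of multilinear polynomials over $\mQ$, with supports $S_j$, whose ideal contains $\bar P$.

\begin{theorem}\label{geom}
For every $\bar P$ and every $\bl\in\mR^m_{>0}$,
$$\sum_in_i\bl_i-r_\bl(\bar P)\ \le\ \alpha(\bl)\ \le\ \max_Z\,k(Z)\cdot\bl,$$
where $Z$ runs over the irreducible closed subsets of $\mX$ in which the rational points are Zariski dense.
\end{theorem}

A line in a projectivized linear fibre of dimension $k_i-1$ has anticanonical degree $k_i$. So the upper bound is the one suggested by the conjectures of Batyrev and Manin \cite{BM}. When $\mX$ has the expected fibres and is the only subvariety attaining the maximum, we also determine the constant $A$.

\begin{theorem}\label{HL}
Let $m\ge2$, let every $P_j$ have support $\{1,\dots,m\}$, and put $g=(n_1-c,\dots,n_m-c)$. Let $\bl\in\mR^m_{>0}$. Assume that
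\begin{equation}\label{hyp}
\begin{gathered}
\mX\text{ is irreducible},\qquad k(\mX)=g,\\
k(Z)\cdot\bl<g\cdot\bl\ \text{ for every irreducible closed }Z\subsetneq\mX.
\end{gathered}
\end{equation}
Then $\fS$ and $\fJ$ converge and are positive, and for some $\delta>0$
$$N(\tau\bl)=\fS\fJ\,e^{\tau g\cdot\bl}\bigl(1+O(e^{-\delta\tau})\bigr).$$
\end{theorem}

\begin{corollary}\label{cor}
Let $m\ge2$ and let every $P_j$ have support $\{1,\dots,m\}$. The formula of Claim \ref{birch} holds in each of the following cases.
\begin{enumerate}
\item Every non-trivial complex linear combination of the $P_j$ has geometric rank at least $(m+3)c$.
\item $n_1=\dots=n_m=n>mc$, and $\bar P$ lies in a certain non-empty Zariski open set of systems.
\end{enumerate}
\end{corollary}

If $n<mc$ the formula fails for every system, because of the zeros with $x_1=0$.

\begin{remark}
The two bounds of Theorem \ref{geom} agree under \eqref{hyp}, and also when the maximum is attained at a product of linear subspaces. We do not prove that the upper bound is an equality in general. Thus Theorem \ref{main} does not always come with a formula for $g$ and $A$. Our implied constants are not effective.
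\end{remark}

The argument runs as follows. When all blocks but the $i$-th are fixed, the solutions form a lattice. Up to a bounded error, the logarithm of the number of its points of size at most $e^{t_i}$ is a convex function of $t_i$ with integer slopes. This classical fact also underlies Davenport's shrinking lemma \cite[Chapter 12]{Da}. We define $\alpha$ as an upper limit and deduce that its partial derivatives are integers. Euler's identity then shows that $\alpha$ is linear on each chamber, say $\alpha(t)=g\cdot t$.

So inside a chamber we have the bound $N(t)\ll e^{g\cdot t+\ep|t|}$ not only for a given box but also for all the neighbouring ones. A lattice with a successive minimum near $e^{t_i}$, or with the wrong number of minima below $e^{t_i}$, has relatively many more points in one of the neighbouring boxes. Such lattices therefore contribute little. For the remaining lattices the number of points is proportional to $e^{g_it_i}$, so $e^{-g\cdot t}N(t)$ satisfies the Cauchy criterion with an exponentially small error. Its limit cannot be zero, since that would contradict the definition of $\alpha$.

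The short vectors of these lattices also span linear spaces of dimension $g_i$ in a minimal subvariety carrying most of the solutions. This gives Theorem \ref{geom}. The idea of passing from many integer solutions to a subvariety is again Davenport's \cite{Da}. For Theorem \ref{HL} we follow the determinant of a typical lattice as the box grows.

\section{Definitions}\label{sec-def}

\begin{definition}
Let $\bL\subset\mZ^n$ be a lattice, that is, a subgroup of any rank $r\ge0$.
\begin{enumerate}
\item We write $1\le\mu_1\le\dots\le\mu_r$ for its successive minima with respect to $\|\cdot\|$. We put $\mu_0=0$, and $\mu_j=\infty$ for $j>r$.
\item For $u\in\mR$ we put $\theta_\bL(u)=\#\{v\in\bL:\|v\|\le e^u\}$.
\item For an integer $s\ge0$ and $\eta>0$, we say that $\bL$ has an {\it $(s,\eta)$-gap at $u$} if $\mu_s\le e^{u-\eta}$ and $\mu_{s+1}>e^{u+\eta}$.
\item For a subspace $L\subset\mR^n$ we write $v(L)$ for the Euclidean volume in $L$ of $L\cap[-1,1]^n$.
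\end{enumerate}
\end{definition}

\begin{definition}
Let $\bar P$ and $\mX$ be as in the introduction.
\begin{enumerate}
\item For $Y\subset V$ we write $Y(t)$ for the set of integer points of $Y$ with $\|x_i\|\le e^{t_i}$ for all $i$. The standard basis of $\mR^m$ is $\be_1,\dots,\be_m$.
\item We put $T_i(t)=\pi_i(\mX(t))$. For $y\in T_i(t)$ the integer points of $\mX\cap\pi_i^{-1}(y)$ form a lattice $\bL_i(y)\subset\mZ^{n_i}$. We write $\bL_i(x)$ for $\bL_i(\pi_i(x))$.
\item Until Theorem \ref{exp} is proved, $\alpha(\bl)$ denotes $\limsup_{\tau\to\infty}\tau^{-1}\log N(\tau\bl)$.
\item The {\it singular series} is $\fS=\sum_{q\ge1}S_q$, where
$$S_q=q^{-\dim V}\sum_a\sum_{x\bmod q}\exp\bigl(2\pi\sqrt{-1}\,a\cdot\bar P(x)\bigr)$$
and $a$ runs over the elements of order $q$ in $(\mQ/\mZ)^c$.
\item The {\it singular integral} $\fJ$ is the integral of the Leray measure $dx/d\bar P$ over the real points of $\mX$ with $\|x\|\le1$ at which the Jacobian has rank $c$.
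\item The {\it geometric rank} of a multilinear form $P$ with support $\{1,\dots,m\}$ is the codimension in $V$ of the locus $\partial P/\partial x_i=0$. It does not depend on $i$, by \cite{KMZ}.
\end{enumerate}
\end{definition}

\begin{remark}
Every lattice contains $0$, so $T_i(t)$ does not depend on $t_i$. We have
\begin{equation}\label{fib}
N(t)=\sum_{y\in T_i(t)}\theta_{\bL_i(y)}(t_i).
\end{equation}
\end{remark}

In Section \ref{sec-gn} the implied constants depend only on $n$ unless indicated. Afterwards they may depend on $\bar P$ and on the cones and subvarieties under discussion, but never on $t$.

\section{Results from the geometry of numbers}\label{sec-gn}

The following consequence of Minkowski's second theorem is standard; see \cite[Lemma 5]{Da2} and \cite[Chapter 12]{Da}.

\begin{claim}\label{mink}
A lattice $\bL\subset\mZ^n$ of rank $r$ has a basis $b_1,\dots,b_r$ such that $\|\sum_ja_jb_j\|\asymp\max_j|a_j|\mu_j$ for all $a\in\mR^r$. Moreover $\det\bL\asymp\mu_1\cdots\mu_r$.
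\end{claim}

It follows that
\begin{equation}\label{phi}
\theta_\bL(u)\asymp e^{\phi(u)},\qquad\text{where }\ \phi(u)=\sum_{j=1}^r\max(0,u-\log\mu_j).
\end{equation}
In particular
\begin{equation}\label{dbl}
\theta_\bL(u+h)\ll e^{nh}\theta_\bL(u)\ \ \text{for } h\ge0,\qquad\text{and}\qquad \theta_\bL(u)\gg e^{ru}/\det\bL .
\end{equation}

\begin{claim}\label{gap}
Suppose that $\bL$ has an $(s,\eta)$-gap at $u$. Let $L$ be the real span of the vectors of $\bL$ of norm at most $e^{u+\eta}$, so that $\dim L=s$. Let $0\le h\le\eta$.
\begin{enumerate}
\item We have
$$\theta_\bL(u+h)=\frac{v(L)\,e^{s(u+h)}}{\det(\bL\cap L)}\bigl(1+O(e^{-\eta})\bigr)=e^{sh}\theta_\bL(u)\bigl(1+O(e^{-\eta})\bigr).$$
\item Use the basis of $\bL\cap L$ given by Claim \ref{mink}. The vectors counted by $\theta_\bL(u+h)$ have their coordinates in the box $|a_j|\le C_ne^{u+h}/\mu_j$, where $C_n\ge1$ depends only on $n$. This box has sides at least $e^\eta$ and contains $O(\theta_\bL(u+h))$ integer points.
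\item A polynomial of degree $\le D$ that is not identically zero on $L$ vanishes at only $O_D(e^{-\eta}\theta_\bL(u+h))$ of these vectors.
\end{enumerate}
\end{claim}

\begin{proof}
All the vectors in question lie in $\bL\cap L$, whose minima are $\mu_1,\dots,\mu_s$. This lattice has a fundamental domain of diameter $O(\mu_s)=O(e^{u-\eta})$. Comparing volumes gives the first equality in (1). Its main term at $h=0$ is $\asymp\theta_\bL(u)$ by Claim \ref{mink} and \eqref{phi}, and the second equality follows. Part (2) also follows from Claim \ref{mink} and \eqref{phi}. Part (3) follows from (2) and the Schwartz--Zippel lemma.
\end{proof}

The next statement says that a lattice without a gap has more points than expected at a nearby radius.

\begin{claim}\label{nogap}
For $s\in\mR$ and $\eta>0$ put
$$E=e^{2s\eta}\theta_\bL(u-2\eta)+e^{-2s\eta}\theta_\bL(u+2\eta).$$
\begin{enumerate}
\item If $s$ is at distance $\beta$ from $\mZ$, then $\theta_\bL(u)\ll e^{-2\beta\eta}E$.
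\item If $s\ge0$ is an integer and $\bL$ has no $(s,\eta)$-gap at $u$, then $\theta_\bL(u)\ll e^{-\eta}E$.
\end{enumerate}
\end{claim}

\begin{proof}
The function $\psi(w)=\phi(w)-sw$ is convex, with right derivative
$$\psi'(w)=\#\{j\ge1:\mu_j\le e^w\}-s.$$
By \eqref{phi} we have to show that $\max_\pm\psi(u\pm2\eta)-\psi(u)$ is at least $2\beta\eta$ in case (1), and at least $\eta$ in case (2). By convexity this difference is at least $2\eta|\psi'(u)|$. This proves (1), and it proves (2) when $\psi'(u)\ne0$.

Suppose that $\psi'(u)=0$, so that $\psi$ attains its minimum at $u$. If $\mu_s>e^{u-\eta}$, then $\psi'\le-1$ on $[u-2\eta,u-\eta]$, and so $\psi(u-2\eta)\ge\psi(u)+\eta$. If $\mu_{s+1}\le e^{u+\eta}$, then $\psi'\ge1$ on $[u+\eta,u+2\eta]$, and so $\psi(u+2\eta)\ge\psi(u)+\eta$.
\end{proof}

\section{The growth exponent}

This section contains the proof of Theorem \ref{exp}. By \eqref{fib} and \eqref{dbl},
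\begin{equation}\label{lip}
N(t)\le N(t+h\be_i)\ll e^{n_ih}N(t)\qquad\text{for }h\ge0.
\end{equation}
Hence $0\le\alpha(\bl+h\be_i)-\alpha(\bl)\le n_ih$. So $\alpha$ is Lipschitz, and by its definition it is homogeneous of degree one.

Given a compact set $K\subset\mR^m_{>0}$ and $\ep>0$, we can find finitely many points $\bl'$ such that each $\bl\in K$ is coordinatewise below one of them with $\alpha(\bl')\le\alpha(\bl)+\ep$. Since $N$ is monotone, it follows that
\begin{equation}\label{upper}
N(t)\ll_\ep e^{\alpha(t)+\ep|t|}
\end{equation}
on every compact subcone of $\mR^m_{>0}$, for every $\ep>0$.

\begin{proposition}\label{lin}
For each chamber $\cC$ there is $g\in G$ such that $\alpha(\bl)=g\cdot\bl$ on $\cC$.
\end{proposition}

\begin{proof}
Suppose that $\alpha$ is differentiable at $\bl$. Let $s=\partial_i\alpha(\bl)$, and let $\beta$ be the distance from $s$ to $\mZ$. Fix $0<h<\bl_i/2$. We apply Claim \ref{nogap}(1) with $u=\tau\bl_i$ and $\eta=\tau h$ to each lattice in \eqref{fib}, and sum. This gives
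$$N(\tau\bl)\ll e^{-2\beta h\tau}\Bigl(e^{2sh\tau}N\bigl(\tau(\bl-2h\be_i)\bigr)+e^{-2sh\tau}N\bigl(\tau(\bl+2h\be_i)\bigr)\Bigr).$$
Letting $\tau\to\infty$ we obtain
$$\alpha(\bl)\le-2\beta h+\max\bigl(\alpha(\bl-2h\be_i)+2sh,\ \alpha(\bl+2h\be_i)-2sh\bigr).$$
As $h\to0$ the right side is $\alpha(\bl)-2\beta h+o(h)$. Hence $\beta=0$.

So the gradient $g$ of $\alpha$ at $\bl$ lies in $G$, and $\alpha(\bl)=g\cdot\bl$ by Euler's identity. By Rademacher's theorem the points of differentiability are dense. Therefore the finitely many closed sets $\{\bl:\alpha(\bl)=g\cdot\bl\}$, $g\in G$, cover $\mR^m_{>0}$. Their intersections with $\cC$ are pairwise disjoint and $\cC$ is connected. So one of them contains $\cC$.
\end{proof}

From now on we call $(\cC,g)$ a {\it linear cone} if $\cC\subset\mR^m_{>0}$ is a non-empty open convex cone, $g\in G$, and $\alpha(t)=g\cdot t$ on $\cC$. Every chamber gives a linear cone.

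\begin{proposition}\label{most}
Let $(\cC,g)$ be a linear cone and $\cC'\subset\cC$ a compact subcone. There is $\rho>0$ such that, for all $t\in\cC'$ and all $i$, the number of $x\in\mX(t)$ for which $\bL_i(x)$ has no $(g_i,\rho|t|)$-gap at $t_i$ is $O(e^{g\cdot t-\rho|t|/2})$.
\end{proposition}

\begin{proof}
Put $\eta=\rho|t|$. Choose $\rho\le1/2$ so small that the points $t\pm2\eta\be_i$, for $t\in\cC'$, lie in a fixed compact subcone of $\cC$. By Claim \ref{nogap}(2) and \eqref{fib}, the number in question is
$$\ll e^{-\eta}\bigl(e^{2g_i\eta}N(t-2\eta\be_i)+e^{-2g_i\eta}N(t+2\eta\be_i)\bigr).$$
By \eqref{upper} this is $\ll_\ep e^{g\cdot t-\eta+2\ep|t|}$. Take $\ep=\rho/4$.
\end{proof}

\begin{proposition}\label{asym}
Let $(\cC,g)$ be a linear cone. There is $A>0$ such that on each compact subcone $\cC'\subset\cC$ we have $N(t)=Ae^{g\cdot t}(1+O(e^{-\delta|t|}))$ for some $\delta>0$.
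\end{proposition}

\begin{proof}
We may enlarge $\cC'$ and assume that it is convex. Choose a compact subcone $\cC''\subset\cC$ that contains $\cC'$ in its interior, and let $\rho$ be given by Proposition \ref{most} for $\cC''$. Put $M(t)=e^{-g\cdot t}N(t)$. Let $t\in\cC''$ with $\rho|t|\ge1$, and let $0\le h\le1$. By \eqref{fib},
$$M(t+h\be_i)-M(t)=e^{-g\cdot t}\sum_{y\in T_i(t)}\Bigl(e^{-g_ih}\theta_{\bL_i(y)}(t_i+h)-\theta_{\bL_i(y)}(t_i)\Bigr).$$
If $\bL_i(y)$ has a $(g_i,\rho|t|)$-gap at $t_i$, then the summand is $O(e^{-\rho|t|}\theta_{\bL_i(y)}(t_i))$ by Claim \ref{gap}(1). Otherwise it is $O(\theta_{\bL_i(y)}(t_i))$ by \eqref{dbl}. We bound the first group of terms by \eqref{upper} and the second by Proposition \ref{most}. This gives
$$M(t+h\be_i)-M(t)\ll e^{-\rho|t|/2}.$$

Now let $t,t'\in\cC'$, with $|t|$ large and $|t|\le|t'|\le2|t|$. We can pass from $t$ to $t'$ by $O(|t|)$ steps of the form $\pm h\be_i$, $0\le h\le 1$, staying within a bounded distance of the segment $[t,t']$. Every intermediate point $t''$ lies in $\cC''$ and has $|t''|\ge|t|-O(1)$. Hence
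$$M(t')-M(t)\ll|t|e^{-\rho|t|/2}.$$
Summing over dyadic ranges, we see that $M(t)$ has a limit $A\ge0$ as $|t|\to\infty$ in $\cC'$, and that $M(t)=A+O(e^{-\rho|t|/3})$. Any two compact subcones lie in a third, so $A$ does not depend on $\cC'$.

If $A$ were zero, we would have $\alpha(\bl)\le g\cdot\bl-\rho|\bl|/3$ for $\bl\in\cC'$. This contradicts $\alpha(\bl)=g\cdot\bl$.
\end{proof}

Propositions \ref{lin} and \ref{asym} prove Theorem \ref{main}. We now deduce Theorem \ref{exp}. By \eqref{lip} the function $\liminf_{\tau\to\infty}\tau^{-1}\log N(\tau\bl)$ is also continuous in $\bl$. It agrees with $\alpha$ on the chambers, hence everywhere. Finally, each $\bl$ lies in the closure of a chamber, so $\alpha(\bl)=g\cdot\bl$ for some $g\in G$. \qed

\section{Subvarieties}

In this section we prove Theorem \ref{geom}. The following statement will also be needed for Theorem \ref{HL}.

\begin{proposition}\label{sub}
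Let $(\cC,g)$ be a linear cone and let $Y\subset\mX$ be Zariski closed. Suppose that $Y$ contains no irreducible closed set $Z$ with dense rational points such that $k_i(Z)\ge g_i$ for all $i$. Then on each compact subcone of $\cC$ we have $\#Y(t)\ll e^{g\cdot t-\delta|t|}$ for some $\delta>0$.
\end{proposition}

\begin{proof}
Fix $\bl\in\cC$. Call a closed set $Z\subset\mX$ {\it large} if
$$\limsup_{\tau\to\infty}\tau^{-1}\log\#Z(\tau\bl)=g\cdot\bl.$$
Suppose that $Y$ is large, and let $Z\subset Y$ be a minimal large closed set. Then $Z$ is irreducible and is the closure of its integer points. By assumption $k_i(Z)<g_i$ for some $i$. Let $Z'$ be the set of points of $Z$ at which the fibre of $\pi_i|_Z$ has local dimension at least $g_i$. By the semicontinuity of fibre dimension, $Z'$ is a proper closed subset of $Z$.

Let $t=\tau\bl$, and take $\rho$ from Proposition \ref{most} for the ray of $\bl$. Consider $y\in T_i(t)$ such that $\bL_i(y)$ has a $(g_i,\rho|t|)$-gap at $t_i$, and let $L$ be the subspace of Claim \ref{gap}. All the points of $\mX(t)$ above $y$ lie in $\{y\}\times L$. If $\{y\}\times L_\mC\subset Z$, then they all belong to $Z'$. Otherwise one of a fixed finite set of equations of $Z$ is not identically zero on $\{y\}\times L$. Then, by Claim \ref{gap}(3), only a proportion $O(e^{-\rho|t|})$ of these points belongs to $Z$. Proposition \ref{most} accounts for the remaining $y$. Thus
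$$\#Z(t)\le\#Z'(t)+O(e^{g\cdot t-\rho|t|/2}).$$
So $Z'$ is large, which contradicts the minimality of $Z$.

We conclude that $\#Y(\tau\bl)\ll e^{\tau(g\cdot\bl-\delta)}$ for some $\delta=\delta(\bl)>0$. If $(1-\ep)\bl\le\bl'\le(1+\ep)\bl$ coordinatewise, then $Y(\tau\bl')\subset Y((1+\ep)\tau\bl)$. For small $\ep$ this gives $\#Y(\tau\bl')\ll e^{\tau(g\cdot\bl'-\delta/2)}$, uniformly in a neighbourhood of $\bl$. The proposition follows by compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Let $\bl$ lie in a chamber, with corresponding vector $g$. The conclusion of Proposition \ref{sub} is false for $Y=\mX$. So there is $Z\subset\mX$ with dense rational points and $k(Z)\cdot\bl\ge g\cdot\bl=\alpha(\bl)$. The vectors $k(Z)$ lie in the finite set $G$, so the upper bound extends to all $\bl$ by continuity.

For the lower bound take a family $\{Q_j\}$ as in the definition of $r_\bl(\bar P)$, scaled to have integer coefficients. We choose $x_1,\dots,x_m$ in this order. When choosing $x_i$ we impose the equations $Q_j=0$ with $\max S_j=i$, which are linear in $x_i$. As $x_i$ runs over the integer points of $[0,e^{t_i}]^{n_i}$, such a $Q_j$ takes $O(\prod_{l\in S_j}e^{t_l})$ values. Take a largest set of these $x_i$ on which all these $Q_j$ are constant, and subtract one of its elements. We get
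$$\gg e^{n_it_i}\prod_{j:\,\max S_j=i}\ \prod_{l\in S_j}e^{-t_l}$$
admissible choices of $x_i$. The product over $i$ gives the lower bound.
\end{proof}

\section{The case of a complete intersection}

In this section we prove Theorem \ref{HL}. We first record an elementary fact about values of polynomials. Its second half is a crude form of Ekedahl's sieve \cite{Ek}, made uniform in the coefficients.

\begin{claim}\label{values}
Fix $s\ge0$ and $C,\delta,\ep>0$. Let $F_1,\dots,F_l\in\mZ[a_1,\dots,a_s]$, with $l\le C$, have degrees at most $C$ and coefficients of size at most $e^{C\tau}$. Suppose that they are not all zero and have no non-constant common factor. Let $\gamma$ be the greatest common divisor of all their coefficients. Let $\cB=\prod_j[-R_j,R_j]$, where $e^{\delta\tau}\le R_j\le e^{C\tau}$, and let $F^*$ be the maximum of $\max_k|F_k|$ on $\cB$. Then, as $\tau\to\infty$, all but a proportion $o(1)$ of the integer points $a\in\cB$ satisfy
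$$\max_k|F_k(a)|\ge e^{-\ep\tau}F^*,\qquad 0<\gcd\nolimits_k F_k(a)\le e^{\ep\tau}\gamma .$$
The term $o(1)$ depends only on $s,C,\delta,\ep$ and $\tau$.
\end{claim}

\begin{proof}
For the first inequality, pick $F_k$ attaining $F^*$, rescale $\cB$ to $[-1,1]^s$, and divide by $F^*$. The resulting polynomials $F$ lie in a compact set not containing $0$. So they are uniformly Lipschitz, and the measure of the set where $|F|\le\beta$ tends to $0$ with $\beta$, uniformly in $F$. The rescaled integer points form a grid of mesh at most $e^{-\delta\tau}$. The first inequality follows.

We prove the second by induction on $s$, the case $s=0$ being trivial. Write $a=(a',a_s)$ and $F_k=\sum_{\nu=0}^DF_{k\nu}(a')a_s^\nu$, where $D=\lceil C\rceil$. The $F_{k\nu}$ have no non-constant common factor. By induction, $\gamma'=\gcd_{k,\nu}F_{k\nu}(a')$ satisfies $0<\gamma'\le e^{\ep\tau/2}\gamma$ for almost all $a'$.

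By Gauss's lemma the $F_k$ are coprime in $\mQ(a')[a_s]$. So $\sum_kU_kF_k=1$ for some $U_k\in\mQ(a')[a_s]$ of degree at most $D$. Solving for the $U_k$ by Cramer's rule, we find a non-zero $U\in\mZ[a']$ in the ideal of $\mZ[a]$ generated by the $F_k$. It has bounded degree and coefficients of size $e^{O(\tau)}$. By the Schwartz--Zippel lemma, $U(a')\ne0$ for almost all $a'$.

Fix $a'$ with both properties. For every $a_s$ the integer $q=\gcd_kF_k(a)/\gamma'$ divides $U(a')$. By the divisor bound it takes only $e^{o(\tau)}$ values. Suppose that the same $q$ occurs for $D+1$ distinct values of $a_s$. The coefficients of the polynomials $F_k(a',\cdot)/\gamma'$ have no common divisor, so $q$ divides the Vandermonde determinant of these values. Hence an interval of length less than $q^{1/D^2}$ contains at most $D$ values of $a_s$ giving $q$. So each $q>e^{\ep\tau/2}$ occurs for a proportion $O(e^{-\ep\tau/(2D^2)}+e^{-\delta\tau})$ of the $a_s$. Summing over the $e^{o(\tau)}$ possible $q$ completes the induction.
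\end{proof}

For the rest of the section we assume \eqref{hyp}. There are only finitely many vectors $k(Z)$, so \eqref{hyp} holds on an open convex cone $\cC\ni\bl$. Since $r_t(\bar P)\le c|t|$, Theorem \ref{geom} shows that $(\cC,g)$ is a linear cone. Let $A$ be the constant of Proposition \ref{asym}. We have to show that $A=\fS\fJ$. By Proposition \ref{sub}, on compact subcones of $\cC$ we have
\begin{equation}\label{negl}
\#Y(t)=o(N(t))\quad\text{for every closed }Y\subsetneq\mX.
\end{equation}

Put $V'=V_1\times\dots\times V_{m-1}$, $n'=\dim V'$ and $|t|'=t_1+\dots+t_{m-1}$. For $y\in V'$ let $J(y)$ be the $c\times n_m$ matrix of the map $x_m\mapsto\bar P(y,x_m)$. Its $c\times c$ minors $D_k(y)$ are homogeneous of degree $c$ in each block. Every $\pi_i$ maps $\mX$ onto $\pi_i(V)$ with linear fibres. Since $k_m(\mX)=n_m-c$, the minors are not all zero. So
$$W=\{x\in\mX:\operatorname{rank}J(\pi_m(x))<c\}$$
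is a proper closed subset of $\mX$.

We say that $y$ has {\it full rank} if $J(y)$ has rank $c$. For real $y$ of full rank put
$$\D(y)=\Bigl(\sum_kD_k(y)^2\Bigr)^{1/2},\qquad\omega(y)=\frac{v(\ker J(y))}{\D(y)}.$$
The set $W$ has Leray measure zero, so Fubini's theorem gives $\fJ=\int_{\|y\|\le1}\omega(y)\,dy$.

For integer $y$ of full rank let $\iota(y)=\gcd_kD_k(y)$. This is the index of $J(y)\mZ^{n_m}$ in $\mZ^c$, and
$$\det\bL_m(y)=\D(y)/\iota(y).$$
For any integer $y$, let $\nu_q(y)$ be the number of $a\in(\mQ/\mZ)^c$ of order $q$ with $aJ(y)=0$. Counting the characters of the cokernel, we get $\iota(y)=\sum_q\nu_q(y)$ when $y$ has full rank, and only divisors $q$ of $\iota(y)$ contribute. Summing over $x_m$ in the definition of $S_q$, we see that $S_q$ is the mean of $\nu_q(y)$ over $y\bmod q$. In particular $S_q\ge0$.

\begin{claim}\label{sum}
Let $t=\tau\bl$, and write $\hat y=(e^{-t_i}y_i)_{i<m}$. Let $\cE\subset T_m(t)$ be a set of points of full rank such that all but $o(N(t))$ points of $\mX(t)$ lie above $\cE$. Then, as $\tau\to\infty$,
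$$\prod_{i<m}e^{-n_it_i}\sum_{y\in\cE}\omega(\hat y)\iota(y)\longrightarrow A.$$
\end{claim}

\begin{proof}
Take $\rho$ from Proposition \ref{most}. If $y\in\cE$ and $\bL_m(y)$ has a $(g_m,\rho|t|)$-gap at $t_m$, then Claim \ref{gap}(1) gives
$$\theta_{\bL_m(y)}(t_m)=(1+o(1))e^{g_mt_m}\omega(y)\iota(y).$$
For the other $y\in\cE$ we have $e^{g_mt_m}\omega(y)\iota(y)\ll\theta_{\bL_m(y)}(t_m)$ by \eqref{dbl}, and these terms add up to $o(N(t))$ by Proposition \ref{most}. So $N(t)\sim e^{g_mt_m}\sum_{y\in\cE}\omega(y)\iota(y)$. It remains to note that $\omega(y)=e^{-c|t|'}\omega(\hat y)$.
\end{proof}

We compare this sum with a truncated one. For $Q\ge1$ put
$$\iota_Q=\sum_{q\le Q}\nu_q,\qquad\omega_Q=\omega\cdot\min\bigl(1,\max(0,2Q\D-1)\bigr),$$
with $\omega_Q=0$ at the points that do not have full rank. Let $\fS(Q)=\sum_{q\le Q}S_q$ and $\fJ(Q)=\int_{\|y\|\le1}\omega_Q(y)\,dy$. These increase to $\fS$ and $\fJ$.

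The function $v$ is Lipschitz on the Grassmannian. The entries of the orthogonal projection onto $\ker J(y)$ are polynomials divided by $\D(y)^2$. So on the unit cube both $\omega_Q$ and its Lipschitz constant are $O(Q^{O(1)})$. Also $\nu_q\le q^c$, and $\nu_q(y)$ depends only on $y\bmod q$. We split the sum over $y$ into residue classes and compare Riemann sums with integrals. For $Q\le e^{\min t_i}$ this gives
\begin{equation}\label{trunc}
\prod_{i<m}e^{-n_it_i}\sum_{y\in T_m(t)}\omega_Q(\hat y)\iota_Q(y)=\fS(Q)\fJ(Q)+O\bigl(Q^{O(1)}e^{-\min t_i}\bigr).
\end{equation}

\begin{proposition}\label{half}
We have $0<\fS,\fJ<\infty$ and $\fS\fJ\le A$. Moreover $\dim W\le\dim\mX-2$.
\end{proposition}

\begin{proof}
By \eqref{negl}, Claim \ref{sum} applies to the set of all points of full rank. Comparing with \eqref{trunc} for fixed $Q$ gives $\fS(Q)\fJ(Q)\le A$. Since $\fS(Q)\ge1$, and $\fJ(Q)>0$ for large $Q$, the first statement follows.

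Let $\Gamma$ be the scheme of pairs $(a,y)$ with $a\ne0$ and $aJ(y)=0$. For a prime $p$ we have $S_p=p^{-n'}\#\Gamma(\mF_p)$. Suppose that $\Gamma_\mC$ has a component of dimension at least $n'-1$. This component is defined over a number field. By the Lang--Weil estimate, $S_p\gg1/p$ for all large primes $p$ that split completely in this field. Then $\fS$ diverges, a contradiction. So $\dim\Gamma_\mC\le n'-2$.

Hence, for $j\ge1$, the set of $y$ at which $J(y)$ has rank $c-j$ has dimension at most $n'-2-j$. The fibres of $\mX$ above it have dimension $g_m+j$. Therefore $\dim W\le n'+g_m-2=\dim\mX-2$.
\end{proof}

For the opposite inequality we show that $\det\bL_m(x)$ is usually almost as large as it can be. For an integer point $x\in\mX$ put $\ell(x)=\log\det\bL_m(x)$ if $x\notin W$, and $\ell(x)=0$ if $x\in W$. On $\mX(t)$ we have
\begin{equation}\label{triv}
0\le\ell(x)\le c|t|'+O(1).
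\end{equation}

\begin{proposition}\label{det}
For every $\ep>0$, all but $o(N(\tau\bl))$ points $x\in\mX(\tau\bl)$ satisfy $\ell(x)\ge c\tau|\bl|'-\ep\tau$.
\end{proposition}

\begin{proof}
Let $\Psi(t)$ be the mean of $\ell$ on $\mX(t)$. Choose a compact subcone $\cC'\subset\cC$ with $\bl$ in its interior, and take $\rho$ from Proposition \ref{most}. Choose $0<\kappa\le\rho$ so that $\cC'$ contains all points lying coordinatewise between $\bl$ and $(1+\kappa)\bl$. For $1\le i\le m$ consider
$$t=\tau\bl+\kappa\tau(\bl_1,\dots,\bl_{i-1},0,\dots,0),\qquad h=\kappa\tau\bl_i\le\rho|t|.$$
We claim that
\begin{equation}\label{step}
\Psi(t+h\be_i)-\Psi(t)\ge\begin{cases}ch-o(\tau)&\text{if }i<m,\\-o(\tau)&\text{if }i=m.\end{cases}
\end{equation}

By Proposition \ref{half} there is a dense Zariski open subset of $\pi_i(V)$ above which the fibres of $\mX$ have dimension $g_i$ and meet $W$ in codimension at least $2$. Call $y\in T_i(t)$ {\it good} if it lies in this open set and $\bL_i(y)$ has a $(g_i,\rho|t|)$-gap at $t_i$. Consider the weights
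$$\frac{\theta_{\bL_i(y)}(t_i)}{N(t)}\qquad\text{and}\qquad\frac{\theta_{\bL_i(y)}(t_i+h)}{N(t+h\be_i)}.$$
By \eqref{negl} and Proposition \ref{most}, the first weights of the good $y$ add up to $1-o(1)$. By Claim \ref{gap}(1) and Proposition \ref{asym}, the ratio of the two weights is $1+o(1)$, uniformly for good $y$. Since $\ell=O(\tau)$, it is enough to prove \eqref{step} for the means of $\ell$ above a single good $y$, uniformly in $y$. For $i=m$ this is clear, because $\ell$ is constant above $y$.

Let $i<m$ and let $y$ be good. Then $\bL_i(y)$ has rank $g_i$. Let $\{b_j\}$ be its basis from Claim \ref{mink}. Substituting $x_i=\sum_ja_jb_j$ in the minors $D_k$, we obtain forms $F_k(a)$ of degree $c$ with integer coefficients of size $e^{O(\tau)}$. Their common zero set has codimension at least $2$, so they have no non-constant common factor. Let $\cB$ be the box of Claim \ref{gap}(2) for the radius $e^{t_i+h}$, and let $\gamma$ and $F^*$ be as in Claim \ref{values}.

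The points of $\mX(t)$ above $y$ have their coordinates in $e^{-h}\cB$. Those outside $W$ have $\D\ll e^{-ch}F^*$ and $\iota\ge\gamma$, so that
$$\ell(x)\le\log(F^*/\gamma)-ch+O(1).$$
For large $\tau$ such points exist, by Claim \ref{gap}(3). So the right side is non-negative, and the inequality also holds for the points in $W$. On the other hand, fix $\ep'>0$. By Claims \ref{values} and \ref{gap}(2), all but a proportion $o(1)$ of the points of $\mX(t+h\be_i)$ above $y$ satisfy
$$\ell(x)\ge\log(F^*/\gamma)-2\ep'\tau .$$
As $\ell\ge0$, $\log(F^*/\gamma)=O(\tau)$ and $\ep'$ is arbitrary, this proves \eqref{step}.

Adding the $m$ inequalities \eqref{step} gives
$$\Psi((1+\kappa)\tau\bl)\ge\Psi(\tau\bl)+c\kappa\tau|\bl|'-o(\tau).$$
We apply this with $(1+\kappa)^{-j}\tau$ in place of $\tau$, for all $j\ge1$ such that $(1+\kappa)^{-j}\tau\ge\sqrt\tau$, and add up. We obtain $\Psi(\tau\bl)\ge c\tau|\bl|'-o(\tau)$. The proposition now follows from \eqref{triv} and Markov's inequality.
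\end{proof}

\begin{proof}[Proof of Theorem \ref{HL}]
Let $t=\tau\bl$ and $Q=e^{2\ep\tau}$, with $\ep>0$ so small that \eqref{trunc} applies and its error term tends to $0$. Let $x\notin W$ satisfy the inequality of Proposition \ref{det}, and put $y=\pi_m(x)$. Then $\D(\hat y)/\iota(y)\ge e^{-\ep\tau}$. Since $\D(\hat y)\ll1$ and $\iota(y)\ge1$, for large $\tau$ we get $\D(\hat y)\ge1/Q$ and $\iota(y)\le Q$. So Claim \ref{sum} applies to the set $\cE$ of points of full rank with these two properties. On $\cE$ we have $\omega(\hat y)\iota(y)=\omega_Q(\hat y)\iota_Q(y)$. Hence $A\le\fS\fJ$ by \eqref{trunc}. Together with Proposition \ref{half} this gives $A=\fS\fJ$.
\end{proof}

\section{High rank and general systems}

It remains to prove Corollary \ref{cor}. Let $m\ge2$ and let every $P_j$ have support $\{1,\dots,m\}$. For $x\in V$ let $J_i(x):V_i\to\mC^c$ be the linear map obtained from $\bar P$ by fixing all blocks but the $i$-th, and let $K_i(x)$ be its kernel. For $i\ne j$ define the bilinear map $H_{ij}(x):V_i\times V_j\to\mC^c$ in the same way. Let $\mD$ be the set of $x\in\mX$ such that some $J_i(x)$ is not onto, or the values of some $H_{ij}(x)$ on $K_i(x)\times K_j(x)$ do not span $\mC^c$. This set is closed.

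\begin{proposition}\label{crit}
If $\mD$ has codimension $>mc$ in $V$, then \eqref{hyp} holds for $\bl=(1,\dots,1)$.
\end{proposition}

\begin{proof}
Outside $\mD$ the scheme defined by $\bar P$ is smooth of codimension $c$. So it is a complete intersection whose singular locus has codimension at least $(m-1)c+1\ge2$. It is normal by Serre's criterion and connected because it is a cone. Hence $\mX$ is irreducible. Since $\mX\not\subset\mD$, we have $k(\mX)=g$.

Let $Z\subset\mX$ be irreducible and closed, with $\sum_ik_i(Z)\ge\sum_ig_i=\dim V-mc$. We must show that $Z=\mX$. At a general point of $Z$ the tangent spaces to the $m$ fibres lie in different summands $V_i$. So $\dim Z\ge\sum_ik_i(Z)$, and $Z\not\subset\mD$. It follows that $k_i(Z)\le g_i$ for all $i$, and so $k(Z)=g$. Thus $Z$ contains the whole fibre of $\pi_i|_\mX$ through each point of a dense open subset of $Z$, for every $i$.

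Let $z\notin\mD$ be a smooth point of this open subset. Take $i\ne j$, $u\in K_i(z)$ and $w\in K_j(z)$. Extend $u$ and $w$ to holomorphic vector fields $\xi$ and $\zeta$ near $z$, with $\xi(x)\in K_i(x)$ and $\zeta(x)\in K_j(x)$. Both are tangent to $Z$. Hence so is
$$[\xi,\zeta](z)=\partial_u\zeta-\partial_w\xi,\qquad\text{where }\partial_u\zeta\in V_j,\ \ \partial_w\xi\in V_i.$$
Differentiating $J_j\zeta=0$ and $J_i\xi=0$ gives
$$J_j\,\partial_u\zeta=J_i\,\partial_w\xi=-H_{ij}(u,w).$$
So the map $J_1\oplus\dots\oplus J_m:V\to(\mC^c)^m$ sends the bracket to the vector with $H_{ij}(u,w)$ in place $i$, with $-H_{ij}(u,w)$ in place $j$, and with zeros elsewhere. Since $z\notin\mD$, these vectors span a space of dimension $(m-1)c$. The kernel $\bigoplus_iK_i(z)$ of this map lies in $T_zZ$. Therefore
$$\dim Z\ge\dim V-mc+(m-1)c=\dim\mX.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
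By Theorem \ref{HL} it suffices to check the hypothesis of Proposition \ref{crit}.

(1) Put $r=(m+3)c$. For fixed $a\in\mC^c\setminus\{0\}$ the locus $aJ_i(x)=0$ has codimension at least $r$. So the locus where $J_i$ is not onto has codimension at least $r-c+1$.

At any other point of $\mD$ some form $aH_{ij}(x)$ vanishes on a product of two subspaces of codimension $c$, so it has rank at most $2c$. For fixed $a$, suppose that this rank condition holds on a subvariety of codimension $b$. The condition does not involve $x_i$ or $x_j$. Taking $x_i$ in the left kernel of $aH_{ij}(x)$, we see that $aJ_j$ vanishes in codimension at most $b+2c$. So $b\ge r-2c$. Letting $a$ vary, we conclude that $\mD$ has codimension at least $r-3c+1>mc$.

(2) If $(m,c)=(2,1)$, we take $P_1$ non-degenerate. Its rank is at least $3$, so $\mD=\{x_1=0\}\cup\{x_2=0\}$, which has codimension $n>2$. Now let $(m,c)\ne(2,1)$.

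The points with some $x_i=0$ form a set of codimension $n>mc$. Fix $x$ with all $x_i\ne0$. By counting the dimension of the incidence variety, it is enough to show that $x\in\mD$ is a condition of codimension $>mc$ on $\bar P$. Choose complements $V_i^\circ$ to $\mC x_i$ in $V_i$. The vector $\bar P(x)$, the restrictions of the $J_i(x)$ to $V_i^\circ$, and the restrictions of the $H_{ij}(x)$, $i<j$, to $V_i^\circ\times V_j^\circ$ are independent sets of coefficients of $\bar P$.

The condition $\bar P(x)=0$ has codimension $c$. Given this, the condition that $J_i(x)$ is not onto has codimension $n-c$. The total is $n>mc$. If all the $J_i(x)$ are onto, then each $K_i(x)\cap V_i^\circ$ has dimension $n-1-c\ge(m-1)c$. The condition that the values of $H_{ij}(x)$ on the product of two of these spaces do not span $\mC^c$ has codimension $(n-1-c)^2-c+1$. In this case the total is at least $(m-1)^2c^2+1>mc$.
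\end{proof}

\end{document}
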